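\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{proposition}[teo]{Proposition}
\newtheorem{coro}[teo]{Corollary}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\GSp}{{\rm GSp}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\A}{{\mathbb{A}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\HH}{{\mathbb{H}}}
\newcommand{\OO}{{\mathcal{O}}}
\newcommand{\m}{{\mathfrak{m}}}
\newcommand{\n}{{\mathfrak{n}}}
\newcommand{\g}{{\mathfrak{g}}}
\newcommand{\Qpb}{{\overline{\Q}_p}}

\begin{document}
\title{{\bf Level $1$ $p$-adic modularity in higher dimension: the case of regular primes}}
\author{Claude}
\date{Autonomous unpublished manuscript}
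\maketitle

\begin{abstract}
Let $p$ be a regular prime, $p=2$ included. We prove that every $p$-adic representation of $G_\Q$ which is unramified outside $p$ and whose residual constituents are cyclotomic, of any dimension, is a direct summand of a $p$-adically modular representation of level $1$. This follows from an $R=\T$ theorem for symplectic representations of dimension congruent to $0$ or $6$ modulo $8$, with no condition at $p$ and no large image hypothesis. The Hecke algebra is shown to be large by comparing the complex and the $p$-adic size of a determinant of Hecke eigenvalues.
\end{abstract}

\section{Introduction}

This article is about continuous representations $\rho: G_\Q \to \GSp_{2n}(\Qpb)$, unramified outside $p$, whose multiplier is the cyclotomic character $\chi$. Suppose that $p$ is regular, that $2n \equiv 0$ or $6 \pmod 8$, and that the semisimplified reduction of $\rho$ is that of
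$$\chi^{1-n}\oplus\chi^{2-n}\oplus \cdots \oplus \chi^{n}.$$
We prove that $\rho$ is $p$-adically modular of level $1$: it is a point of the $p$-adic Hecke algebra generated by the everywhere unramified cusp forms on $\GL_{2n}$ that are regular algebraic and symplectic (theorem \ref{teo:main}). For $p=2$ and $p=3$ the residual hypothesis says only that $\rho(G_{\Q(\zeta_p)})$ is a pro-$p$ group. After adding a complement, the result applies to representations of any dimension and parity, self-dual or not (corollary \ref{cor:stable}).\\

Let us explain where the question comes from. The level $1$ weight $2$ case of Serre's conjecture was proved by Dieulefait [Di] and by Khare and Wintenberger [K-W]. A residual representation is lifted to a compatible family of conductor $1$, and the family is examined at a small prime. Two things are needed there. The first is that the reduction is a sum of cyclotomic characters, as Tate and Serre proved for $p=2$ and $p=3$. The second is a modularity theorem for representations unramified outside $p$ with such a reduction; in [Di] it is the theorem of Skinner and Wiles. We prove a $p$-adic form of the second ingredient in arbitrarily large dimension. The case to be treated is a very degenerate one: the residual constituents have large multiplicities, the reduction is trivial if $p=2$, and there is no auxiliary prime at which to impose a Steinberg condition.

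In dimension $2$, the density of modular points in deformation spaces goes back to the infinite fern of Gouv\^{e}a and Mazur [G-M] and to B\"{o}ckle [Bo]. For reducible reductions see [De], and for level $1$ modulo $2$ see [N-S] and [Be]. The recent results of [Th], [D-T] and [Op], which allow degenerate residual images, also concern dimension $2$. In higher dimension, the closest works are [Ch1], [HMS] and [H-S], where the fern is used to show that automorphic points on unitary groups fill out certain components of a deformation space. We use neither the fern nor patching.\\

The proof runs as follows. Put $d=n^2+n$. Since $p$ is regular, the Galois group in question is close to being free. We deduce that all our representations are points of a single integral domain $R$, of dimension at most $1+d$, which surjects onto the Hecke algebra $\T$. It remains to see that $\dim \T\geq 1+d$, in agreement with a conjecture of Emerton [Em]. There are about $X^d$ level $1$ eigenforms of weight at most $X$. With their Hecke eigenvalues we build a non-zero integer whose logarithm is $O(X^{d+1}\log X)$. A positive proportion of the eigenforms are points of $\T$. If $\T$ were too small, these points would satisfy so many congruences that the $p$-adic valuation of our integer would be at least a constant times $X^{d+d/(d-1)}$, which is impossible.

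The main point is thus that the rationality and the complex size of Hecke eigenvalues force a $p$-adic Hecke algebra to be large. Several ingredients are borrowed. The determinant argument is modelled on the method of Bombieri and Pila [B-P], in the $p$-adic form of Heath-Brown [HB]. The use of Rankin--Selberg convolutions to get linear independence is taken from Duke and Kowalski [D-K], with a positivity remark of Brumley [Br]. Lemma \ref{lem:many} is a quantitative form of the density of algebraic vectors used in [E-P]. Medvedovsky [Me] bounded from below the dimension of mod $p$ Hecke algebras for $\GL_2$ by a different counting argument. The freeness of the Galois group at a regular prime was used by Greenberg [Gre] to construct representations with open image.\\

Remark: Our result falls short of Serre's conjecture in higher dimension. It gives $p$-adic, not classical, modularity, and it does not supply the first ingredient above. See section 5.

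\section{Level $1$ eigenforms, congruences and a determinant}

In this section $p$ is any prime. We fix $n\geq 3$ with $n\equiv 0$ or $3 \pmod 4$, put $d=n^2+n$, and fix an isomorphism $\C\cong\Qpb$. The valuation is normalized by $v(p)=1$. Implied constants depend only on $n$, $p$ and the ideal $\m$ introduced below.

Let $L$ be the lattice of rank $2n+1$ of the form $E_7\oplus E_8^k$ or $A_1\oplus E_8^k$, and let $G=\SO(L)$. This group is compact over $\mathbb{R}$ and split reductive over every $\Z_\ell$. Its dimension is $n^2+d$ and its dual group is $\Sp_{2n}$. For a dominant weight $\lambda=(\lambda_1\geq\dots\geq\lambda_n\geq0)$ put $|\lambda|=\sum\lambda_i$, and let $V_\lambda\subseteq L_\Q^{\otimes|\lambda|}$ be the absolutely irreducible representation of highest weight $\lambda$. The level $1$ forms of weight $\lambda$ make up the $\Q$-vector space
$$M(\lambda)=\{f: G(\A_f)/G(\hat{\Z})\to V_\lambda \;:\; f(\gamma g)=\gamma f(g) \mbox{ for } \gamma\in G(\Q)\}.$$
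For a prime $\ell$, let $t_{\ell,i}$ be the Hecke operators whose eigenvalues on a form with Satake parameter $c_\ell\in\Sp_{2n}(\C)$ are given by
$$\det(1+x\,\ell^{1/2}c_\ell)=\sum_{i=0}^{2n} t_{\ell,i}\,x^i .$$

\begin{lema}\label{lem:int}
The operator $t_{\ell,i}$ is a $\Z[1/\ell]$-linear combination of double cosets, and $\ell^{\,n^2+|\lambda|}\,t_{\ell,i}$ preserves a lattice in $M(\lambda)$.
\end{lema}

\begin{proof}
The representation $\wedge^i$ of $\Sp_{2n}$ is a sum of irreducible representations with highest weights $\nu_j=(1^j,0^{n-j})$, where $j\equiv i \pmod 2$. The character of the one of weight $\nu_j$, multiplied by $\ell^{\,j(2n-j)/2}$, is the Satake transform of an integral combination of the double cosets $T_{\nu_k}$ with $k\leq j$ (cf. [Gro], section 3). So $\ell^{\,n^2}t_{\ell,i}$ is an integral combination of the $T_{\nu_k}$. An element of one of these double cosets maps $L\otimes\Z_\ell$ into $\ell^{-1}L\otimes\Z_\ell$. Hence $\ell^{|\lambda|}T_{\nu_k}$ preserves the lattice of those $f$ with $f(g)\in (gL)^{\otimes|\lambda|}$ for all $g$.
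\end{proof}

By an {\it eigensystem} $\theta$ of weight $\lambda$ we mean a system of eigenvalues of the $t_{\ell,i}$ on $M(\lambda)\otimes\C$. We need the following known results.\\

(a) (Arthur [Ar], Ta\"{\i}bi [Ta]; see also [C-L], chapter 8.) Each eigensystem occurs exactly once in $\bigoplus_\lambda M(\lambda)\otimes\C$. It determines, and is determined by, a parameter $\bigoplus_i\Pi_i[e_i]$. Here $\Pi_i$ is a self-dual level $1$ cuspidal representation of $\GL_{m_i}$ over $\Q$, symplectic for $e_i$ odd and orthogonal for $e_i$ even, and $\sum m_ie_i=2n$. The parameter has Satake parameters $c_\ell$ and infinitesimal character $\{\pm(\lambda_j+n-j+\frac12)\}$. We call $\theta$ {\it stable} if its parameter is a single cuspidal representation $\Pi_\theta$ of $\GL_{2n}$.

(b) (Clozel [Cl], Th\'{e}or\`{e}me 3.13 and Lemme 4.9.) The conjugates under ${\rm Aut}(\C)$ of a regular algebraic cuspidal representation are again cuspidal. Hence ${\rm Aut}(\C)$ permutes the stable eigensystems of each weight. The $\Pi_i$ in (a) are tempered at infinity.

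(c) ([BLGGT], Theorem 2.1.1, which includes the sign theorem of Bella\"{\i}che and Chenevier.) For stable $\theta$ there is a continuous representation $\rho_\theta:G_\Q\to\GSp_{2n}(\Qpb)$, unramified outside $p$ and with multiplier $\chi$, such that $\tr\wedge^i\rho_\theta({\rm Frob}_\ell)=\theta(t_{\ell,i})$ for all $\ell\neq p$.

(d) (See [Co].) The Satake eigenvalues of $\Pi_\theta$ at $\ell$ have absolute value at most $\ell^{1/2}$. For distinct stable $\theta,\theta'$, the function $L(s,\Pi_\theta\times\Pi_{\theta'})$ is entire of finite order, and satisfies the usual functional equation with conductor $1$.\\

For an integer $X\geq 2$, let $S(X)$ be the set of stable eigensystems with $|\lambda|\leq X$.

\begin{lema}\label{lem:count}
There are $O(X^d)$ eigensystems with $|\lambda|\leq X$, and $O(X^{n^2})$ of them are not stable.
\end{lema}

\begin{proof}
There are $O(X^n)$ weights, and $\dim M(\lambda)\ll\dim V_\lambda\ll X^{n^2}$ by Weyl's formula. This gives the first bound.

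Consider a constituent $\Pi_i$ of a parameter, and put $a_i=\lfloor m_i/2\rfloor$. If $m_i=1$, it is trivial. Otherwise it is, by [Ar], the transfer of a level $1$ discrete automorphic representation of a split classical group of rank $a_i$, tempered at infinity, with a regular integral infinitesimal character of size $O(X)$. Such a representation is cuspidal and cohomological. It therefore contributes to the cohomology of a fixed arithmetic quotient, with coefficients in one of $O(X^{a_i})$ algebraic representations, each of dimension $O(X^{a_i^2})$. The dimension of this cohomology is at most a constant times that of the coefficients. So there are $O(X^{a_i(a_i+1)})$ possibilities for $\Pi_i$.

If $\theta$ is not stable, then every $a_i$ is at most $n-1$, and $\sum a_i\leq n$. Thus $\sum a_i(a_i+1)\leq n^2$.
\end{proof}

Let $\HH$ be the polynomial ring over $\Z_p$ in the $t_{\ell,i}$ with $\ell\neq p$. It acts on the continuous $\Z_p$-valued functions on the compact set
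$$Y=G(\Q)\backslash G(\A_f)/\prod_{\ell\neq p}G(\Z_\ell)=\coprod_{j=1}^h\Phi_j\backslash G(\Z_p),$$
where the $\Phi_j$ are finite groups. This action commutes with right translation by $G(\Z_p)$. Sending $f$ to $g\mapsto g_p^{-1}f(g)$ identifies $M(\lambda)\otimes\Q_p$ with the space of $G(\Z_p)$-equivariant maps $Y\to V_\lambda\otimes\Q_p$.

An eigensystem gives a homomorphism $\theta:\HH\to\OO_\theta$, where $\OO_\theta$ is the ring of integers of a finite extension of $\Q_p$. We say that $\theta$ {\it belongs to} the inverse image $\m\subset\HH$ of the maximal ideal, and that $\m$ is {\it modular} if some eigensystem, stable or not, belongs to it.

\begin{lema}\label{lem:many}
Let $\m$ be modular.

{\rm (i)} There is $\eta>0$ such that $v(\theta(x))\geq\eta$ for all $x\in\m$ and all $\theta$ belonging to $\m$.

{\rm (ii)} For large $X$, the number of $\theta\in S(X)$ belonging to $\m$ is $\gg X^d$.
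\end{lema}

\begin{proof}
Let $K_r\subset G(\Z_p)$ be the subgroup acting trivially on $L/p^rL$, and let $C_r$ be the finite $\HH$-module of functions $Y/K_r\to\F_p$.

Suppose that $\theta$ belongs to $\m$. Regard an eigenform as an equivariant map on $Y$, and take its coordinates in a basis of $V_\lambda\cap L^{\otimes|\lambda|}$. Scale it so that all coordinates take values in $\OO_\theta$ and one of them, $\varphi$, takes a unit value. As $K_1$ acts trivially on this lattice modulo $p$, the eigenfunction $\varphi$ modulo $p$ lies in $(C_1)_\m\otimes\OO_\theta/p$. In particular $(C_1)_\m\neq0$. Choose $e$ with $\m^e(C_1)_\m=0$. For $x\in\m$ we get $\theta(x)^e\varphi\equiv0\pmod p$, which proves (i) with $\eta=1/e$.

The normal subgroup $K_2$ is torsion free, so it acts freely on $Y$. For $r\geq2$ the module $C_r$ is therefore free over the local ring $\F_p[K_2/K_r]$, and so is its non-zero direct summand $(C_r)_\m$. Hence
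$$\dim (C_r)_\m\geq[K_2:K_r]\gg p^{\,r(n^2+d)}. \qquad\qquad (1)$$

Let $P_X$ be the module of continuous functions $Y\to\Z_p$ whose right translates span over $\Q_p$ a sum of representations $V_\lambda$ with $|\lambda|\leq X$. Then $P_X/p$ embeds in the space of functions $Y\to\F_p$, and as Hecke modules
$$P_X\otimes\Q_p\cong\bigoplus_{|\lambda|\leq X}M(\lambda)\otimes V_\lambda^\vee\otimes\Q_p. \qquad\qquad (2)$$
We claim that $C_r\subseteq P_X/p$ if $X\geq (2n+1)^2\,p^r\max_j|\Phi_j|$.

Take a point of $Y/K_r$, lying in the $j$-th part of $Y$, and let $U$ be its inverse image in $G(\Z_p)$. Every function $\Z/p^r\to\F_p$ is a combination of the binomial polynomials of degree less than $p^r$. So there is a polynomial $\phi$ in the matrix entries, of degree at most $(2n+1)^2p^r$, which is $\Z_p$-valued on $G(\Z_p)$ and reduces to the characteristic function of $U$. The product $\prod_{\gamma\in\Phi_j}\phi(\gamma g)$ has the same reduction and is left $\Phi_j$-invariant. Its degree is at most $X$. Extended by zero to $Y$, it lies in $P_X$, and the claim follows.

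Take $r$ as large as the claim allows. By (1), (2) and (a), the sum of $\dim V_\lambda$ over the eigensystems belonging to $\m$ with $|\lambda|\leq X$ is $\gg X^{n^2+d}$. Each term is $O(X^{n^2})$, so there are $\gg X^d$ terms. By lemma \ref{lem:count}, only $O(X^{n^2})$ of them are not stable.
\end{proof}

Next we show that small Hecke operators suffice to separate the elements of $S(X)$ linearly. An {\it index} is a family $\mu=(\mu_\ell)_{\ell\neq p}$ of partitions with at most $2n$ parts, almost all empty. Put
$$m(\mu)=\prod_\ell\ell^{|\mu_\ell|},\qquad s_\mu(\theta)=\prod_\ell s_{\mu_\ell}(c_\ell),$$
where $s_{\mu_\ell}$ is the Schur polynomial in the $2n$ eigenvalues of the Satake parameter of $\theta$. For stable $\theta$ these numbers are real, because $\Pi_\theta$ is unitary and self-dual.

\begin{lema}\label{lem:indep}
There is a constant $B$ such that, for large $X$, the matrix $(s_\mu(\theta))$ with rows $\theta\in S(X)$ and columns the indices with $m(\mu)\leq X^B$ has linearly independent rows.
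\end{lema}

\begin{proof}
Fix a smooth function $w\geq0$ supported in $[1/2,2]$ with $w(1)=1$. Let $Q=q^{2n}$, with $q$ a positive integer prime to $p$, and consider the Gram matrix
$$H(\theta,\theta')=\sum_\mu w(m(\mu)/Q)\,s_\mu(\theta)s_\mu(\theta').$$
The index for which $\mu_\ell$ has $2n$ parts equal to ${\rm ord}_\ell(q)$ has $m(\mu)=Q$ and $s_\mu(\theta)=1$, since $\det c_\ell=1$. Thus $H(\theta,\theta)\geq1$.

Let $\theta\neq\theta'$. By Cauchy's identity, $\sum_\mu s_\mu(\theta)s_\mu(\theta')m(\mu)^{-s}$ is the function $L^{(p)}(s)$ obtained from $L(s,\Pi_\theta\times\Pi_{\theta'})$ by removing the Euler factor at $p$. So, $\tilde w$ being the Mellin transform of $w$,
$$H(\theta,\theta')=\frac1{2\pi i}\int_{{\rm Re}\,s=3}L^{(p)}(s)\,\tilde w(s)\,Q^s\,ds .$$
By (d), $|L(s,\Pi_\theta\times\Pi_{\theta'})|\leq\zeta(2)^{4n^2}$ on this line. By (b), the archimedean factor is a product of $2n^2$ factors $\Gamma_\C(s+k)$, with integers $0\leq k\ll X$. We have
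$$|\Gamma(3+k-it)/\Gamma(-2+k+it)|\leq(k+2+|t|)^5 .$$
The functional equation therefore gives $L^{(p)}(-2+it)\ll(X+|t|)^{10n^2}$.

The function $L^{(p)}$ is entire, and of polynomial growth in the strip by the Phragm\'{e}n--Lindel\"{o}f principle. The function $\tilde w$ is entire and decays rapidly. Moving the integral to ${\rm Re}\,s=-2$ we obtain
$$H(\theta,\theta')\ll Q^{-2}X^{10n^2}.$$
Since $|S(X)|\ll X^d$, we can choose $Q$, bounded by a fixed power of $X$, so that $H$ is strictly diagonally dominant. It is then invertible, and only indices with $m(\mu)\leq2Q$ contribute to it.
\end{proof}

For modular $\m$, let $\T_\m$ be the closure of the image of $\HH$ in $\prod_\theta\OO_\theta$, the product being over all {\it stable} $\theta$ belonging to $\m$. It is a non-zero compact local ring without $p$-torsion. By (c) and the Chebotarev theorem, the $\rho_\theta$ glue to a continuous determinant with values in $\T_\m$, unramified outside $p$, whose coefficients generate $\T_\m$ topologically. Hence $\T_\m$ is a complete Noetherian local ring ([Ch2], Example 2.32 and section 3.1).

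\begin{proposition}\label{prop:lower}
For every prime $p$ and every modular $\m$ we have $\dim\T_\m\geq1+d$.
\end{proposition}

\begin{proof}
Let $X$ be large and $N=|S(X)|$. The number $m(\mu)^{1/2}s_\mu(\theta)$ is a polynomial with integer coefficients in the $\theta(t_{\ell,i})$, of degree at most $|\mu_\ell|$ in those attached to $\ell$. So there is $x_\mu\in\Z[t_{\ell,i}]\subset\HH$ with
$$\theta(x_\mu)=m(\mu)^{\,n^2+X+1/2}s_\mu(\theta).$$
For $\theta\in S(X)$ this is an algebraic integer by lemma \ref{lem:int}. By (d) we have $|s_{\mu_\ell}(c_\ell)|\leq(2n\ell^{1/2})^{|\mu_\ell|}$, so $|\theta(x_\mu)|\leq m(\mu)^{X+O(1)}$.

By lemma \ref{lem:indep} we can choose indices $\mu_1,\dots,\mu_N$ with $m(\mu_j)\leq X^B$ such that
$$D=\det\big(\theta(x_{\mu_j})\big)_{\theta\in S(X),\,1\leq j\leq N}\neq0 .$$
By (b), ${\rm Aut}(\C)$ permutes the rows. Hence $D^2$ is a non-zero rational integer, and
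$$v(D)\log p\leq\log|D|\leq \log N!+O(NX\log X)\ll X^{d+1}\log X. \qquad\qquad (3)$$

Suppose that $\dim\T_\m\leq d$, and let $\n$ be the maximal ideal of $\T_\m$. Then $\dim\T_\m/p\leq d-1$, so there is $C$ with
$$\dim_{\F_p}\T_\m/(p,\n^j)\leq Cj^{\,d-1}\qquad\mbox{for all } j\geq1.$$
For $j=0,1,2,\dots$ in turn, lift a basis of $(p,\n^j)/(p,\n^{j+1})$ to $\n^j$. We get a sequence $y_1,y_2,\dots$ such that every element of $\T_\m$ is a convergent $\Z_p$-linear combination of the $y_i$, and $y_i\in\n^j$ whenever $i>Cj^{\,d-1}$. (If the sequence is finite, continue it by zeros.) Lemma \ref{lem:many}(i) extends to $\n$ by continuity. So, for every stable $\theta$ belonging to $\m$,
$$v(\theta(y_i))\geq\eta\big((i/C)^{1/(d-1)}-1\big).$$

Let $N_0$ be the number of $\theta\in S(X)$ belonging to $\m$, and consider an $N_0\times N_0$ minor of our matrix taken from these rows. Expand each column in terms of the $y_i$. The minor becomes a convergent $\Z_p$-linear combination of determinants $\det(\theta(y_{i_k}))$ with $i_1<\dots<i_{N_0}$. Its valuation is therefore at least
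$$\eta\sum_{i=1}^{N_0}\big((i/C)^{1/(d-1)}-1\big)\gg N_0^{1+1/(d-1)}\gg X^{d+d/(d-1)},$$
by lemma \ref{lem:many}(ii). The entries in the other rows are integral, so Laplace expansion gives $v(D)\gg X^{d+d/(d-1)}$. This contradicts (3) for large $X$.
\end{proof}

Let $\rho:G_\Q\to\GSp_{2n}(\Qpb)$ be continuous and unramified outside $p$, with multiplier $\chi$. It defines a homomorphism $\theta_\rho$ on $\HH$, by $t_{\ell,i}\mapsto\tr\wedge^i\rho({\rm Frob}_\ell)$, and hence a maximal ideal $\m$, which depends only on the semisimplified reduction $\bar\rho$. We call $\bar\rho$ {\it modular} if $\m$ is. We call $\rho$ {\it $p$-adically modular of level $1$} if, in addition, $\theta_\rho$ factors through a continuous homomorphism $\T_\m\to\Qpb$.

Write $\omega$ for the reduction of $\chi$. The constant function in $M(0)$ has Satake eigenvalues $\ell^{\,i-1/2}$ with $1-n\leq i\leq n$. Therefore $\bigoplus_{i=1-n}^n\omega^i$ is modular.

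In the next section we shall see that, for regular $p$ and $\bar\rho$ a sum of powers of $\omega$, the lower bound of proposition \ref{prop:lower} leaves no room for a representation outside $\T_\m$. This will prove our main result.

\begin{teo}\label{teo:main}
Let $p$ be $2$ or an odd regular prime, and let $2n\geq 6$ be congruent to $0$ or $6$ modulo $8$. Let $\rho:G_\Q\to\GSp_{2n}(\Qpb)$ be continuous and unramified outside $p$, with multiplier $\chi$. Assume that $\bar\rho$ is a sum of powers of $\omega$ and is modular. Then $\rho$ is $p$-adically modular of level $1$, and $\T_\m$ is an integral domain of dimension $1+n^2+n$.

The assumptions on $\bar\rho$ hold if $\bar\rho\cong\bigoplus_{i=1-n}^n\omega^i$. For $p=2$ or $3$ they hold whenever $\rho(G_{\Q(\zeta_p)})$ is a pro-$p$ group.
\end{teo}

The last assertion is clear for $p=2$. For $p=3$, duality forces $1$ and $\omega$ to have the same multiplicity in $\bar\rho$. Note also that any odd multiplier can be changed into $\chi$ by a twist, since every even character of $\Z_p^\times$ with values in $\Qpb^\times$ is a square.

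\section{Universal symplectic deformations and their properties}

From now on $p$ is $2$ or an odd regular prime. Let $\Omega$ be the maximal pro-$p$ extension of $\Q(\zeta_p)$ unramified outside $p$ and $\infty$. Put
$$\Gamma=\Gal(\Omega/\Q),\qquad P=\Gal(\Omega/\Q(\zeta_p)),\qquad\Delta=\Gamma/P .$$
A $p$-adic representation unramified outside $p$ factors through $\Gamma$ exactly when its residual constituents are powers of $\omega$. The structure of $\Gamma$ is classical (see [NSW], chapter X, and [Ma] for $p=2$):\\

$\bullet$ For odd $p$, the group $P$ is a free pro-$p$ group. By Kummer theory its Frattini quotient is, as a $\Delta$-module, the sum of the characters $\omega^j$ with $j=0$ and $j=1,3,\dots,p-2$, each taken once.

$\bullet$ For $p=2$, the group $\Gamma=P$ is the free pro-$2$ product of the group of order $2$ generated by a complex conjugation $c$ and a group $\Z_2$, with generator $\gamma$.\\

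Fix $\bar\rho$ as in theorem \ref{teo:main}. Its constituents are permuted by $\omega^a\mapsto\omega^{1-a}$, without fixed points if $p$ is odd. So $\bar\rho$ is the reduction of a diagonal representation
$$\rho_0=\chi^{a_1}\oplus\dots\oplus\chi^{a_n}\oplus\chi^{1-a_1}\oplus\dots\oplus\chi^{1-a_n}:\Gamma\to\GSp_{2n}(\Z_p).$$
Let $\mathcal{X}$ be the set of all continuous $\rho:\Gamma\to\GSp_{2n}(\Qpb)$ with multiplier $\chi$ and semisimplified reduction $\bar\rho$. Write $\g=\mathfrak{sp}_{2n}$. Outside characteristic $2$, an involution with multiplier $-1$ has centralizer $\mathfrak{gl}_n$ in $\g$, so its $(-1)$-eigenspace on $\g$ has dimension $d$.

\begin{lema}\label{lem:family}
There are a power series ring $A$ over $\Z_p$, in finitely many variables, and a continuous $\rho_A:\Gamma\to\GSp_{2n}(A)$ with multiplier $\chi$ and reduction $\bar\rho$, such that every element of $\mathcal{X}$ is isomorphic to a specialization of $\rho_A$.
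\end{lema}

\begin{proof}
Let $\rho\in\mathcal{X}$. It is defined over a finite extension $E$ of $\Q_p$, with ring of integers $\OO$, which we enlarge when necessary. We first find a self-dual stable lattice on whose reduction $P$ acts trivially.

Choose a stable lattice and a basis in which $\rho$ is upper triangular modulo a uniformizer $\pi$. Adjoin $\varpi=\pi^{1/2n}$ and rescale the basis so that the $(i,j)$ entry is multiplied by $\varpi^{\,j-i}$. This gives a stable lattice $\Lambda$ with diagonal reduction, on which $P$ acts trivially. The dual lattice $\Lambda^*$ for the symplectic form is also stable, and $P$ acts trivially on its reduction.

After a further extension of $E$, the theory of elementary divisors gives a basis $e_i$ and scalars $u_i$ with $\Lambda=\bigoplus\OO e_i$ and $\Lambda^*=\bigoplus\OO u_i^2e_i$. Put $\Lambda'=\bigoplus\OO u_ie_i$. Both $u_j^2\langle e_i,e_j\rangle$ and $u_i^2\langle e_i,e_j\rangle$ are integral, so $u_iu_j\langle e_i,e_j\rangle$ is integral. The determinant of the latter matrix equals $\det\langle e_i,u_j^2e_j\rangle$, a unit. So $\Lambda'$ is self-dual.

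For any endomorphism, the valuation of a matrix entry in the basis of $\Lambda'$ is the mean of its valuations in the bases of $\Lambda$ and $\Lambda^*$. Apply this to $\rho(g)$ for $g\in\Gamma$ and to $\rho(h)-1$ for $h\in P$. We see that $\Lambda'$ is stable and that $P$ acts trivially on its reduction.

Let $p$ be odd. The reduction of $\Lambda'$ is a sum of eigenspaces for $\Delta$. These are isotropic, and the eigenspace of $\omega^a$ is dual to that of $\omega^{1-a}$. So, in a suitable symplectic basis, $\rho$ has the same reduction as $\rho_0$. Let $A$ be the ring representing the lifts of this reduction to $\GSp_{2n}$ with multiplier $\chi$. It is a power series ring, because $H^2(\Gamma,\g(\F_p))=H^2(P,\g(\F_p))^\Delta=0$.

Let $p=2$. The fixed space of $\rho(c)$ is Lagrangian. Choose a symplectic basis of $\Lambda'$ whose first $n$ vectors span it. Then
$$\rho(c)=\begin{pmatrix}1&S\\0&-1\end{pmatrix},\qquad\rho(\gamma)=\begin{pmatrix}\chi(\gamma)&0\\0&1\end{pmatrix}u,$$
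where $S$ is symmetric and reduces to $0$, and $u\in\Sp_{2n}(\OO)$ reduces to $1$. Let $A$ be the power series ring in the entries of a symmetric matrix $S$ and in the coordinates of $u$ on the formal group of $\Sp_{2n}$. The two matrices are congruent to $1$ modulo the maximal ideal of $A$, and the first has square $1$. By the structure of $\Gamma$, they define $\rho_A$.
\end{proof}

\begin{lema}\label{lem:irred}
Some specialization of $\rho_A$ is absolutely irreducible.
\end{lema}

\begin{proof}
Divide the $2n$ basis vectors into two non-empty classes. Suppose that an algebra of matrices contains a diagonal matrix with distinct entries and, for every $i,j$ in different classes, a matrix with non-zero $(i,j)$ entry. Then it contains the corresponding elementary matrices, so it is the full matrix algebra.

Let $p$ be odd, let $k$ be a large finite field, and let $\g^{(j)}$ be the $\omega^j$-eigenspace of $\Delta$ on $\g(k)$. We divide the basis vectors according to the sign of complex conjugation in $\rho_0$. The lifts to $W(k)/p^2$ are the $(1+pz)\rho_0$, where $z$ is a cocycle with values in $\g(k)$. The restriction of $z$ to $P$ can be any $\Delta$-equivariant homomorphism. Since $A$ is smooth, each of these lifts comes from a lift $\rho$ to $W(k)$.

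Let $h_j\in P$ generate the $\omega^j$-line of the Frattini quotient, and let $\psi_j$ be the reduction of $(\rho(h_j)-1)/p$. It differs from $z(h_j)$ by a diagonal matrix independent of $z$. Choose $z(h_0)$ diagonal and such that $\psi_0$ has distinct entries. For odd $j$, let $z(h_j)$ be the sum of the root vectors in $\g^{(j)}$. Root vectors have disjoint supports, and those in the $\g^{(j)}$ with $j$ odd cover all entries joining the two classes. So the $\psi_j$ generate $M_{2n}(k)$, and $\rho$ is absolutely irreducible by Nakayama's lemma.

Let $p=2$ and take $S=0$, so that $\rho(c)=c_0={\rm diag}(1,-1)$. We divide the basis vectors according to $c_0$. Absolute irreducibility is a Zariski open condition on $u$, and the elements congruent to $1$ are Zariski dense in $\Sp_{2n}$. So it is enough to find one matrix over $\overline{\Q}_2$, with multiplier $\chi(\gamma)$, which generates the matrix algebra together with $c_0$.

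Let $t$ be diagonal with this multiplier and with distinct entries. Let $b=\exp(\epsilon Z)$, where $Z$ is the sum of all root vectors and $\epsilon\neq0$ is small. Then $bc_0b^{-1}=c_0+\epsilon[Z,c_0]+O(\epsilon^2)$ has all entries joining the two classes non-zero. Thus $b^{-1}tb$ has the required property.
\end{proof}

Let $R^{\rm univ}$ be the universal deformation ring of the determinant of $\Gamma$ attached to $\bar\rho$. It is a complete Noetherian local ring, topologically generated by the coefficients of the characteristic polynomials ([Ch2], section 3.1). Let $R$ be its image under the homomorphism $R^{\rm univ}\to A$ given by $\rho_A$.

\begin{proposition}\label{prop:upper}
The ring $R$ is a complete Noetherian local domain of dimension at most $1+d$. For every $\rho\in\mathcal{X}$, the homomorphism $R^{\rm univ}\to\Qpb$ attached to $\rho$ factors through $R$.
\end{proposition}

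\begin{proof}
Everything except the dimension follows from lemma \ref{lem:family}. Let $\rho:\Gamma\to\GSp_{2n}(\OO)$ be an absolutely irreducible specialization of $\rho_A$. Write $E$ and $k$ for the fraction field and residue field of $\OO$, and $x:R\to E$ for the corresponding point. Since $R$ is a complete local domain, $\dim R=1+{\rm ht}(\ker x)$. This height is at most the dimension of the $E$-vector space of homomorphisms $R\to E[\epsilon]$ lifting $x$.

The image of such a homomorphism is finite over $\Z_p$. So it gives a continuous pseudocharacter $T:\Gamma\to E[\epsilon]$, by which it is determined, and $T(g)=\chi(g)T(g^{-1})$. By the theorem of Nyssen and Rouquier (cf. [Ch2], Theorem 2.22), $T$ is the trace of a deformation $\rho_\epsilon$ of $\rho$, unique up to isomorphism. Uniqueness gives $\rho_\epsilon\cong\rho_\epsilon^\vee\otimes\chi$. Modulo $\epsilon$ this pairing is a non-zero multiple of the symplectic form, so its alternating part is non-degenerate. We may therefore assume that $\rho_\epsilon$ is symplectic with multiplier $\chi$. Then $T=\tr\rho+\epsilon\,\tr(z\rho)$ for some class $z\in H^1(\Gamma,\g(E))$. It follows that
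$$\dim R\leq1+\dim H^1(\Gamma,\g(E)).$$

As $\rho$ is absolutely irreducible, the coboundaries form a space of dimension $\dim\g$. It remains to show that the cocycles form a space of dimension at most $\dim\g+d$.

For $p=2$, a cocycle is determined by its values at $\gamma$ and at $c$, and the latter lies in the $(-1)$-eigenspace of $c$. This gives the bound.

For odd $p$, the space $Z^1(\Gamma,\g(\OO))\otimes k$ embeds in $Z^1(\Gamma,\g(k))$. Here $P$ acts trivially on $\g(k)$. The coboundaries have dimension $\dim\g-\dim\g^{(0)}$, while
$$\dim H^1(\Gamma,\g(k))=\dim{\rm Hom}_\Delta(P,\g(k))=\dim\g^{(0)}+\sum_{j\ {\rm odd}}\dim\g^{(j)}=\dim\g^{(0)}+d.$$
The sum of these two dimensions is $\dim\g+d$.
\end{proof}

\begin{proof}[Proof of theorem \ref{teo:main}]
If $\theta$ is stable and belongs to $\m$, then $\rho_\theta\in\mathcal{X}$ by (c). Proposition \ref{prop:upper} thus gives a continuous homomorphism $R\to\prod_\theta\OO_\theta$. By the Chebotarev theorem and the compactness of $R$, its image is $\T_\m$.

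Now $R$ is a domain of dimension at most $1+d$, and $\dim\T_\m\geq1+d$ by proposition \ref{prop:lower}. A proper quotient of $R$ would have smaller dimension. So
$$R\cong\T_\m ,$$
and this ring has dimension $1+d$. Every $\rho\in\mathcal{X}$ defines a continuous homomorphism $R\to\Qpb$, so it is $p$-adically modular of level $1$.
\end{proof}

\section{Two Applications}

If we allow a complementary summand, the conditions on dimension, duality, parity and residual modularity all disappear.

\begin{coro}\label{cor:stable}
Let $p$ be $2$ or an odd regular prime.

{\rm (i)} Let $\sigma:G_\Q\to\GL_r(\Qpb)$ be any continuous representation, unramified outside $p$, whose residual constituents are powers of $\omega$. Then there are integers $b_j$ such that
$$\sigma\oplus(\sigma^\vee\otimes\chi)\oplus\bigoplus_j(\chi^{b_j}\oplus\chi^{1-b_j})$$
is $p$-adically modular of level $1$.

{\rm (ii)} The field $\Omega$ is the compositum of the fields cut out by those $\rho_\theta$ which factor through $\Gamma$, where $\theta$ runs over the stable level $1$ eigensystems for all $n$.
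\end{coro}

\begin{proof}
(i) Choose $n$ divisible by $4(p-1)$ with $n\geq r(p-1)$. Every power of $\omega$ occurs at least $2r$ times in $\bigoplus_{i=1-n}^n\omega^i$. So this sum contains the semisimplified reduction of $\sigma\oplus(\sigma^\vee\otimes\chi)$. What remains has even dimension and is stable under $\omega^b\mapsto\omega^{1-b}$, so it has the form $\bigoplus_j(\omega^{b_j}\oplus\omega^{1-b_j})$. The displayed representation is symplectic with multiplier $\chi$, and theorem \ref{teo:main} applies to it.

(ii) Suppose that $g\in\Gamma$ is trivial in all these $\rho_\theta$. Then its characteristic polynomial over each of the rings $\T_\m$ in theorem \ref{teo:main} is a power of $x-1$. By (i), $g$ is unipotent in every representation of $\Gamma$ with finite image. Hence $g=1$.
\end{proof}

The second application concerns abelian varieties. Their Hodge--Tate weights are repeated, but theorem \ref{teo:main} makes no assumption at $p$.

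\begin{coro}
Let $p$ be $2$ or $3$. Let $J$ be an abelian variety over $\Q$ of dimension $n\geq3$, with $n\equiv0$ or $3\pmod4$. Assume that $J$ has good reduction outside $p$ and that $\Q(J[p])/\Q(\zeta_p)$ is a $p$-extension. Then the Tate module $V_p(J)$ is $p$-adically modular of level $1$.
\end{coro}

\begin{proof}
A polarization makes $V_p(J)$ symplectic with multiplier $\chi$. It is unramified outside $p$, and the image of $G_{\Q(\zeta_p)}$ is a pro-$p$ group.
\end{proof}

\section{Final Comments}

Regularity of $p$ was used only on the Galois side. Proposition \ref{prop:lower} holds for every prime and every modular residual representation. It gives $R=\T$ whenever the Hecke algebra is known to be a quotient of a deformation ring which is a domain of dimension $1+n^2+n$. For irregular $p$ the group $P$ has relations, and we do not know whether the deformation space is irreducible.\\

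The congruence on $2n$ is the condition for the existence of a definite form of $\SO_{2n+1}$ which is split at all primes. In the other dimensions, $\GSp_4$ among them, we obtain only corollary \ref{cor:stable}. For $p\geq5$ we have not determined which sums of powers of $\omega$ are modular in a fixed dimension. Through (a) and lemma \ref{lem:count}, our results rest on Arthur's classification and on the results which it assumes.\\

Two more steps would be needed to carry out the argument of [Di] in dimension $2n$. One is to show that a point of $\T_\m$ which is crystalline with distinct Hodge--Tate weights is classical. The other is to exclude, or to treat, the mod $2$ or mod $3$ representations of level $1$ with non-cyclotomic constituents. Neither is done here.

\section{Bibliography}

\noindent
[Ar] Arthur, J., {\it The endoscopic classification of representations: orthogonal and symplectic groups}, A.M.S. Colloq. Publ. {\bf 61} (2013)
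\newline
[BLGGT] Barnet-Lamb, T., Gee, T., Geraghty, D., Taylor, R., {\it Potential automorphy and change of weight}, Ann. of Math. {\bf 179} (2014)
\newline
[Be] Bella\"{\i}che, J., {\it Une repr\'{e}sentation galoisienne universelle attach\'{e}e aux formes modulaires modulo $2$}, C. R. Math. {\bf 350} (2012)
\newline
[Bo] B\"{o}ckle, G., {\it On the density of modular points in universal deformation spaces}, Amer. J. Math. {\bf 123} (2001)
\newline
[B-P] Bombieri, E., Pila, J., {\it The number of integral points on arcs and ovals}, Duke Math. J. {\bf 59} (1989)
\newline
[Br] Brumley, F., {\it Effective multiplicity one on $\GL_N$ and narrow zero-free regions for Rankin--Selberg $L$-functions}, Amer. J. Math. {\bf 128} (2006)
\newline
[Ch1] Chenevier, G., {\it On the infinite fern of Galois representations of unitary type}, Ann. Sci. \'{E}c. Norm. Sup. {\bf 44} (2011)
\newline
[Ch2] Chenevier, G., {\it The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, L.M.S. Lecture Note Ser. {\bf 414} (2014)
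\newline
[C-L] Chenevier, G., Lannes, J., {\it Automorphic forms and even unimodular lattices}, Springer (2019)
\newline
[Cl] Clozel, L., {\it Motifs et formes automorphes: applications du principe de fonctorialit\'{e}}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press (1990)
\newline
[Co] Cogdell, J., {\it Lectures on $L$-functions, converse theorems, and functoriality for $\GL_n$}, Fields Inst. Monogr. {\bf 20} (2004)
\newline
[De] Deo, S., {\it On density of modular points in pseudo-deformation rings}, Int. Math. Res. Not. (2023)
\newline
[Di] Dieulefait, L., {\it The level $1$ weight $2$ case of Serre's conjecture}, Rev. Mat. Iberoam. {\bf 23} (2007)
\newline
[D-T] Dotto, A., Thorne, J., {\it On the modularity of residually reducible Galois representations of rank $2$}, preprint (2026), arXiv:2610.41764
\newline
[D-K] Duke, W., Kowalski, E., {\it A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. {\bf 139} (2000)
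\newline
[Em] Emerton, M., {\it Completed cohomology and the $p$-adic Langlands program}, Proc. I.C.M. Seoul (2014)
\newline
[E-P] Emerton, M., Pa\v{s}k\={u}nas, V., {\it On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, J. \'{E}c. polytech. Math. {\bf 7} (2020)
\newline
[G-M] Gouv\^{e}a, F., Mazur, B., {\it On the density of modular representations}, in Computational perspectives on number theory, A.M.S. (1998)
\newline
[Gre] Greenberg, R., {\it Galois representations with open image}, Ann. Math. Qu\'{e}bec {\bf 40} (2016)
\newline
[Gro] Gross, B., {\it On the Satake isomorphism}, L.M.S. Lecture Note Ser. {\bf 254} (1998)
\newline
[HB] Heath-Brown, D. R., {\it The density of rational points on curves and surfaces}, Ann. of Math. {\bf 155} (2002)
\newline
[HMS] Hellmann, E., Margerin, C., Schraen, B., {\it Density of automorphic points in deformation rings of polarized global Galois representations}, Duke Math. J. {\bf 171} (2022)
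\newline
[H-S] Hernandez, V., Schraen, B., {\it The infinite fern in higher dimensions}, preprint (2022)
\newline
[K-W] Khare, C., Wintenberger, J-P., {\it On Serre's conjecture for $2$-dimensional mod $p$ representations of $\Gal(\bar{\Q}/\Q)$}, Ann. of Math. {\bf 169} (2009)
\newline
[Ma] Markshaitis, G. N., {\it On $p$-extensions with one critical number}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 27} (1963)
\newline
[Me] Medvedovsky, A., {\it Nilpotence order growth of recursion operators in characteristic $p$}, Algebra Number Theory {\bf 12} (2018)
\newline
[NSW] Neukirch, J., Schmidt, A., Wingberg, K., {\it Cohomology of number fields}, second edition, Springer (2008)
\newline
[N-S] Nicolas, J-L., Serre, J-P., {\it Formes modulaires modulo $2$: structure de l'alg\`{e}bre de Hecke}, C. R. Math. {\bf 350} (2012)
\newline
[Op] OpenAI, {\it Unrestricted pro-modularity at the prime two}, preprint (2026), github.com/openai/math
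\newline
[Ta] Ta\"{\i}bi, O., {\it Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups}, J. Eur. Math. Soc. {\bf 21} (2019)
\newline
[Th] Thorne, J., {\it Towards the Fontaine--Mazur conjecture for $\GL(2)$}, preprint (2026), arXiv:2608.07186

\end{document}
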